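\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\theoremstyle{remark} \newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}

\title[$C^2$ horospherical foliations]{$C^2$ horospherical foliations and locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We prove that a closed negatively curved manifold whose horospherical foliation is of class $C^2$ is locally symmetric, in every dimension and with no pinching assumption. More generally, for a contact Anosov flow with $C^2$ stable and unstable foliations, we show that the unstable foliation is $C^\infty$ unless the weak unstable foliation is contained in a non trivial foliation of higher dimension. The transverse symplectic form gives one direction of smoothness on almost every stable leaf, and we combine these directions into an elliptic system.
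\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Contact Anosov flows} Let $M$ be a closed connected manifold of dimension $2n+1$, let $\alpha$ be a contact form on $M$ and let $X$ be its Reeb field. Manifolds, contact forms and Riemannian metrics are assumed to be smooth, which means $C^\infty$. The flow $\p^t$ of $X$ is a \textbf{contact Anosov flow} if there is an invariant splitting $\ker\alpha=E^s\oplus E^u$ such that $E^s$ is uniformly exponentially contracted in the future, and $E^u$ in the past. These bundles are tangent to the \textbf{stable} and \textbf{unstable foliations} $W^s$ and $W^u$. The bundles $E^{cs}=E^s\oplus\R X$ and $E^{cu}=E^u\oplus \R X$ are tangent to the \textbf{weak} foliations $W^{cs}$ and $W^{cu}$.

The geodesic flow of a closed connected manifold of negative sectional curvature is a contact Anosov flow. In this case $W^u$ is called the \textbf{horospherical foliation}, and the map $v\mapsto -v$ exchanges it with $W^s$.

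The leaves of these foliations are always smooth, but their transverse regularity is usually low. We say that a foliation is \textbf{of class} $C^\kappa$ if it is locally given by the fibres of a $C^\kappa$ submersion. A foliation with a $C^2$ tangent bundle is of class $C^2$, so our results hold for both of the usual meanings of this expression.

\subsection{Regularity and rigidity} We will call $\p^t$ \textbf{algebraic} if there is a closed $1$-form $\theta$ with $1+\theta(X)>0$ such that the flow of $X/(1+\theta(X))$ is, up to finite covers, smoothly conjugate to the geodesic flow of a negatively curved locally symmetric manifold. When $M$ has dimension three, the work of Ghys \cite{Gh87} and of Hurder and Katok \cite{HK} shows that a contact Anosov flow with $C^2$ foliations is algebraic.

\subsubsection{Smooth foliations} The study of higher dimensions was started by Kanai \cite{Kanai} and by Feres and Katok \cite{FK}, under pinching assumptions. For smooth foliations it was completed by the following result.

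\begin{theo}[Benoist--Foulon--Labourie \cite{BFL}, Besson--Courtois--Gallot \cite{BCG}] \label{smooth_case} A contact Anosov flow whose stable and unstable foliations are smooth is algebraic. A closed negatively curved manifold whose horospherical foliation is smooth is locally symmetric. \end{theo}

\subsubsection{Finite regularity} It is a long standing conjecture that $C^2$ regularity of the horospherical foliation is enough in every dimension (see \cite{Has02} for a survey of this problem). The exponent cannot be lowered: for every $\e>0$, all metrics close enough to a real hyperbolic one have a horospherical foliation of class $C^{2-\e}$ \cite{Has94}.

The known finite regularity versions of Theorem \ref{smooth_case} need more derivatives. The proof in \cite{BFL} uses a number of derivatives that grows with the dimension. Hasselblatt \cite{Has92} showed that $E^u$ is smooth as soon as its regularity exceeds a threshold which depends on the ratio between the extreme rates of contraction, and Guillarmou and de Poyferr\'e \cite{GdP} gave a microlocal version of this result. Under the $C^2$ hypothesis on $E^u$, Hamenst\"adt \cite{Ham} proved that the Liouville measure has maximal entropy. This reduces the problem to Katok's entropy conjecture, which was proved near real and complex hyperbolic metrics by Humbert \cite{Hum}.

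\subsubsection{Results} We prove the conjecture.

\begin{theo} \label{main_riemannian} Let $N$ be a closed connected Riemannian manifold of negative sectional curvature. If its horospherical foliation is of class $C^2$, then $N$ is locally symmetric. \end{theo}

The Riemannian metric plays no part in the passage from $C^2$ to $C^\infty$.

\begin{theo} \label{main_contact} Let $\p^t$ be a contact Anosov flow which is topologically orbit equivalent to the geodesic flow of a closed negatively curved manifold. If $W^s$ and $W^u$ are of class $C^2$, then they are smooth, and $\p^t$ is algebraic. \end{theo}

Both results come from an alternative that holds for all contact Anosov flows. An \textbf{intermediate foliation} is a foliation whose tangent bundle $F$ is $C^1$ and satisfies $E^{cu}\subsetneq F\subsetneq TM$.

\begin{theo} \label{main_alternative} Let $\p^t$ be a contact Anosov flow such that $W^s$ and $W^u$ are of class $C^2$. If there is no intermediate foliation, then $W^u$ is smooth. \end{theo}

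The orbit equivalence in Theorem \ref{main_contact} is only used to exclude intermediate foliations. We do not know how to exclude them for an arbitrary contact Anosov flow.

\subsection{Area preserving actions} A two dimensional analogue of our setting appears in Monclair's treatment in \cite{Mon} of maps $(x,y)\mapsto (f(x),g(y))$ that preserve a continuous area form $\omega(x,y)\,dx\wedge dy$. Having no curvature at his disposal, he works directly with the relation
$$f'(x)g'(y)=\frac{\omega(x,y)}{\omega(f(x),g(y))}.$$
It shows that horizontal lines carry affine parameters in which $f$ is affine, with slope $1/g'(y)$. One transverse derivative at one point therefore controls the dynamics on a whole leaf. This is how he obtains north/south dynamics.

A similar relation holds for the transverse symplectic form $d\alpha$. Stable leaves are affine, the flow acts on each of them through a single matrix $A$, and the transverse derivative is the inverse transpose of $A$. As a consequence, the second derivative of $E^u$ in a stable direction $a$ is multiplied under pull back by at most $\Vert A^{-1}\Vert^2\vert Aa\vert^2$. When $n=1$ this factor is equal to $1$. In general it is unbounded, which is why pinching appears in earlier work. However, it is still equal to $1$ for the most contracted unit vector. We will deduce that $E^u$ is smooth in at least one direction on almost every stable leaf.

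These directions lie on different leaves, and the main difficulty is to use them together. We will show that the leading singularity of $W^u$ is a polynomial of bounded degree along each unstable leaf. It is thus determined by its values on finitely many stable leaves, and the directions of smoothness turn into an overdetermined elliptic system.

Several other ingredients have antecedents. The affine structure on the leaves is that of Weinstein \cite{Wei} and Kanai \cite{Kanai}. Lemma \ref{chain_rule} is an elementary form of the paralinearisation of Bony \cite{Bony} and Alinhac \cite{Ali}, a technique applied to Anosov bundles in \cite{GdP}. Invariant bundles are studied modulo polynomials along the leaves by Tsujii and Zhang \cite{TZ}. Limits of most contracted directions are used by Zeghib \cite{Zeg}, and the use of the Nullstellensatz for overdetermined systems goes back to Smith \cite{Smith}. An alternative between smoothness and an invariant foliation appears, for conjugacies, in the work of Gogolev and Rodriguez Hertz \cite{GRH}. Lemma \ref{north_south} is due to Foulon \cite{Fou}.

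\subsection{Overview} Section \ref{sec:foliations} contains the background on the invariant foliations and their affine structures. In section \ref{sec:singularities}, we define the singular part of $W^u$ and show that it is almost polynomial along the leaves. The directions of smoothness are constructed in section \ref{sec:directions}, and the three theorems are proved in section \ref{sec:smoothness}.

\section{The invariant foliations} \label{sec:foliations}

From now on, $\p^t$ is a contact Anosov flow such that $W^s$ and $W^u$ are of class $C^2$. We set $\omega=d\alpha$ and $d=n+1$. We fix a Riemannian metric on $M$ and a map $f=\p^T$, with $T$ so large that
$$\Vert Df_{\vert E^s}\Vert\le \tfrac12 \quad\text{and}\quad \Vert Df^{-1}_{\vert E^u}\Vert\le \tfrac12 .$$
We will use the following standard facts (see \cite{FH}). The bundles $E^s$ and $E^u$ are Lagrangian for $\omega$. Stable and unstable leaves are smooth immersed copies of $\R^n$, which vary continuously in the $C^\infty$ topology. The flow preserves the volume $\alpha\wedge\omega^n$, and every weak leaf is dense.

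\subsection{Boxes} A \textbf{box} consists of smooth coordinates $(x,p)\in\R^n\times\R^d$ on an open subset of $M$, open balls $U\subset \R^n$ (centred at $0$) and $Y\subset\R^d$, and a map $H:Y\times U\to\R^d$ such that $H(y,0)=y$ and such that the graph of each $H(y,\cdot)$ is an open subset of an unstable leaf. These graphs are the \textbf{plaques} of the box. We write $\hat H(y,x)=(x,H(y,x))$.

All the derivatives $\partial_x^\beta H$ are continuous, $\partial_yH$ is invertible, and $W^u$ is of class $C^\kappa$ if and only if $H$ is $C^\kappa$ for every box. The image of a box by the flow is a box. Since $\p^{-t}$ contracts unstable leaves, every compact subset of an unstable leaf lies in a plaque of some box.

Recall the interpolation inequalities on a ball, for $0\le j\le m$:
\begin{equation} \label{interpolation} \Vert u\Vert_{C^j}\le C\Vert u\Vert_{C^0}^{1-j/m}\Vert u\Vert_{C^m}^{j/m},\qquad \Vert u\Vert_{C^m}\le C\big(\Vert u\Vert_{C^0}+\Vert D^mu\Vert_{C^0}\big). \end{equation}

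\begin{lemma} \label{mixed} Assume that $H(\cdot,x)$ is $C^{\kappa'}$, locally uniformly in $x$. If $\kappa<\kappa'$ is not an integer, then all the derivatives $\partial_x^\beta H$ are $C^\kappa$ on $Y\times U$. \end{lemma}

\begin{proof} Fix an integer $m>\kappa'$. The finite difference of order $m$ of $H$ in the variable $y$, with step $h$, is a function of $x$ which is $O(\vert h\vert^{\kappa'})$ in the $C^0$ norm and is bounded in every $C^j$ norm. By \eqref{interpolation}, it is $O(\vert h\vert^\kappa)$ in every $C^j$ norm. The characterisation of H\"older spaces by finite differences \cite{Tri} shows that each $\partial_x^\beta H(\cdot,x)$ is $C^\kappa$, locally uniformly in $x$. Its derivatives of order less than $\kappa$ in $y$ are Lipschitz in $x$, because the same bounds hold with one more derivative in $x$. \end{proof}

\begin{rem} It would be enough to assume that the weak foliations are of class $C^2$. Indeed, in suitable Darboux coordinates we have $\alpha=dt-q\cdot dx$ and the weak unstable leaves are given by $q=P(y,x)$. The unstable leaves are then cut out by $t=t_0+\int_0^1P(y,\tau x)\cdot x\,d\tau$. \end{rem}

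\subsection{Affine structures} \label{subsec:affine} Let $\nu=TM/E^u$. Along a plaque, the classes of the vectors $\partial_{y_j}\hat H$ form a frame of $\nu$, which is smooth by Lemma \ref{mixed}. Declaring it parallel defines a flat connection on $\nu$ along unstable leaves, the Bott connection. Parallel sections along a plaque are thus identified with vectors of $\R^d$. For an unstable leaf $W$, we denote by $\nu_W$ the space of parallel sections along $W$, and we identify it with $\nu_z$ for each $z\in W$. The class of $X$ is parallel, because the flow preserves $W^u$.

Since $\alpha$ vanishes on $E^u$, we have $\hat H^*\alpha=\sum_j\alpha(\partial_{y_j}\hat H)\,dy_j$. Taking the exterior derivative gives
$$d(\alpha(v))=\omega(\cdot,v) \quad\text{on } W, \text{ for all } v\in\nu_W.$$
The form $\omega$ is a non degenerate pairing between $E^u$ and $\nu/\R X$, and $\alpha(X)=1$. The map
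$$\dev:W\to\nu_W^*,\qquad \dev(z)(v)=\alpha_z(v),$$
is therefore a smooth local diffeomorphism from $W$ to the affine hyperplane of linear forms that take the value $1$ on $X$. This gives $W$ an affine structure. The \textbf{polynomials} of degree at most $\ell$ on $W$ are the functions $P\circ\dev$, where $P$ is a homogeneous polynomial of degree $\ell$ on $\nu_W^*$. If $P\ne0$, then the zero set of $P\circ \dev$ is \textbf{negligible}, i.e. contained in a set of Lebesgue measure zero.

Stable leaves have affine structures for the same reason. We denote all of these flat leafwise connections by $\nabla$. They are invariant under the flow. By Lemma \ref{mixed}, their Christoffel symbols in a box are continuous, and so are all the leafwise derivatives of these symbols.

\subsection{North/south dynamics} A homeomorphism $\gamma$ of $\Ss^n$ has \textbf{north/south dynamics} if it has two fixed points $\gamma^+\neq\gamma^-$ such that $\gamma^{\pm j}\to\gamma^\pm$, locally uniformly on $\Ss^n\setminus\{\gamma^\mp\}$. We include a proof of the following fact for completeness.

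\begin{lemma}[Foulon \cite{Fou}] \label{north_south} A homeomorphism of $\Ss^n$ with north/south dynamics preserves no topological foliation of dimension $m$ with $0<m<n$. \end{lemma}

\begin{proof} Assume that $\gamma$ preserves such a foliation. Let $B=\Delta\times T$ be a foliated chart around $\gamma^+$, whose plaques are the open discs $\Delta\times\{t\}$, and such that $\gamma^-\notin\overline B$. After replacing $\gamma$ with a power, we have $\gamma(B)\subset B$. The induced map $\bar\gamma:T\to T$ has iterates that converge uniformly to a fixed point $t_0$. It is injective on an open neighbourhood $T_0$ of $t_0$, since $\gamma^{-1}$ induces a local inverse. The set $T'=\bigcap_{j\ge0}\bar\gamma^{-j}(T_0)$ is an open neighbourhood of $t_0$, and $\bar\gamma$ maps it injectively into itself.

The charts $B_j=\gamma^{-j}(\Delta\times T')$ increase to $\Ss^n\setminus\{\gamma^-\}$, and distinct plaques of $B_j$ lie in distinct plaques of $B_{j+1}$. Since $m<n$, Baire's Theorem gives a leaf $L$ that contains neither $\gamma^+$ nor $\gamma^-$. Every path in $L$ is contained in some $B_j$, hence in a plaque of $B_j$. It follows that each $L\cap B_j$ is empty or is a single plaque, so $L$ is closed in $\Ss^n\setminus\{\gamma^-\}$. By symmetry, $L$ is closed in $\Ss^n\setminus\{\gamma^+\}$. It is therefore compact and contained in some $B_j$. Then $L$ is a plaque, which is not compact since $m>0$. \end{proof}

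\begin{coro} \label{no_intermediate} If $\p^t$ is topologically orbit equivalent to the geodesic flow of a closed negatively curved manifold $N$, then it has no intermediate foliation. \end{coro}

\begin{proof} An intermediate foliation induces on the transversals of $W^{cu}$ a foliation of dimension $m$, with $0<m<n$, which is invariant under the holonomy of $W^{cu}$. An orbit equivalence preserves weak unstable foliations, so the transversals of the weak unstable foliation of $T^1N$ carry a topological foliation with the same properties. On $T^1\widetilde N$, the weak unstable leaves are the connected fibres of a fibration over the boundary at infinity $\partial\widetilde N\approx\Ss^n$. We obtain a foliation of $\Ss^n$ invariant under $\pi_1(N)$. Non trivial elements of $\pi_1(N)$ have north/south dynamics, which contradicts Lemma \ref{north_south}. \end{proof}

\section{Transverse singularities} \label{sec:singularities}

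We say that a number $\kappa>3/2$ is \textbf{admissible} if it is not an integer and if $W^u$ is of class $C^{\kappa'}$ for some $\kappa'>\kappa$. In this section we fix an admissible $\kappa$, and we denote by $k$ its integer part. By Lemma \ref{mixed}, all the derivatives $\partial_x^\beta H$ are $C^\kappa$, in every box.

\subsection{A chain rule} On a Euclidean space, let $\cM_r$ be the set of signed measures $\psi$ of total variation at most $1$ that are supported in the ball of radius $r$ around $0$ and vanish on polynomials of degree at most $k+1$. The image of such a measure by a linear map $L$ belongs to $\cM_{\Vert L\Vert r}$. We write
$$\langle u,\psi\rangle_y=\int u(y+h)\,d\psi(h).$$
This is $O(r^\kappa)$ if $u$ is $C^\kappa$, and it is $O(r^{k+2})=O(r^{\kappa+1})$ if $u$ is smooth. Here and below, estimates hold as $r\to 0$, uniformly in $\psi\in\cM_r$ and locally uniformly in the base points.

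\begin{lemma} \label{chain_rule} If $G$ and $\chi$ are $C^\kappa$ maps between open subsets of Euclidean spaces, then
$$\langle G\circ\chi,\psi\rangle_y=\langle G,D\chi(y)_*\psi\rangle_{\chi(y)}+DG(\chi(y))\,\langle\chi,\psi\rangle_y+O(r^{\kappa+1/2}).$$
The constant only depends on local $C^\kappa$ bounds for $G$ and $\chi$. \end{lemma}

\begin{proof} We may assume that $y=0$ and $\chi(0)=0$. Set $L=D\chi(0)$. Write $G=T_G+\rho_G$ and $\chi=T_\chi+\rho_\chi$, where $T_G$ and $T_\chi$ are the Taylor polynomials of degree $k$. The remainders are $O(\vert h\vert^\kappa)$, and their derivatives are $O(\vert h\vert^{\kappa-1})$. Since $\chi(h)-Lh=O(\vert h\vert^{3/2})$, we get
\begin{align*} \rho_G(\chi(h))&=\rho_G(Lh)+O(\vert h\vert^{\kappa+1/2}),\\ T_G(\chi(h))&=T_G(T_\chi(h))+DG(0)\rho_\chi(h)+O(\vert h\vert^{\kappa+1}). \end{align*}
Integrate against $\psi$. The polynomial $T_G\circ T_\chi$ contributes $O(r^{k+2})$. In the two other terms, $\rho_G$ and $\rho_\chi$ can be replaced by $G$ and $\chi$, because $\psi$ vanishes on polynomials of degree $k$. \end{proof}

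\subsection{The singular part}

\begin{defi} Given a box, a point $y\in Y$ and a measure $\psi\in\cM_r$ on $\R^d$, the singular part $S_\psi$ is the section of $\nu$ along the plaque of $y$ given by the class of the vector $\big(0,\langle H(\cdot,x),\psi\rangle_y\big)$. \end{defi}

In the parallel frame, we have $S_\psi(x)=\partial_yH(y,x)^{-1}\langle H(\cdot,x),\psi\rangle_y$. This section is linear in $\psi$, it vanishes at $x=0$, and it is $O(r^\kappa)$ in every $C^j$ norm along the plaque. We can see $\psi$ as a measure on $\nu_z$ for any point $z$ of the plaque. With this convention, $\nabla S_\psi$ is independent of the box to leading order.

\begin{lemma} \label{natural} Let $g$ be either $f$ or the identity. Consider two boxes, with singular parts $S^1$ and $S^2$. On the set where both sides are defined, and for every $j\ge1$, we have
$$\nabla^j\big(g_*S^1_\psi\big)=\nabla^jS^2_{g_*\psi}+O(r^{\kappa+1/4}).$$ \end{lemma}

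\begin{proof} Since $g$ preserves $W^u$, we can write locally
$$g\big(\hat H_1(y,x)\big)=\hat H_2\big(\chi(y),\xi(y,x)\big),$$
where $\chi$ and $\xi$ are $C^\kappa$. The action of $g$ on parallel sections of $\nu$ is $L=D\chi(y)$. Fix $x$, and apply Lemma \ref{chain_rule} to both sides in the variable $y$. As $g$ is smooth, the left hand side gives $Dg\big(0,\langle H_1(\cdot,x),\psi\rangle_y\big)$, up to $O(r^{\kappa+1/2})$. With $y'=\chi(y)$, $x'=\xi(y,x)$ and $L'=\partial_y\xi(y,x)$, the right hand side gives, up to the same error,
\begin{equation} \label{three_terms} \Big(0,\int H_2(y'+Lh,x'+L'h)\,d\psi(h)\Big)+\partial_y\hat H_2\,\langle\chi,\psi\rangle_y+\partial_x\hat H_2\,\langle\xi(\cdot,x),\psi\rangle_y. \end{equation}
The third term is tangent to the leaf. The second one is a parallel section of $\nu$ of size $O(r^\kappa)$, because $\langle\chi,\psi\rangle_y$ does not depend on $x$.

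In the first term, we can replace $L'$ by $0$ at the cost of $O(r^{\kappa+1})$. To see this, write $H_2(y'+v,x'')=T(v,x'')+\rho(v,x'')$, where $T$ is the Taylor polynomial of degree $k$ in $v$. The function $T$ is smooth in $(v,x'')$ with uniform bounds, so it contributes $O(r^{k+2})$ with or without $L'$. The remainder satisfies $\vert\partial_{x''}\rho\vert\le C\vert v\vert^\kappa$, so it changes by $O(r^{\kappa+1})$.

Projecting \eqref{three_terms} to $\nu$, we find that $g_*S^1_\psi-S^2_{g_*\psi}$ is the sum of a parallel section and of a section that is $O(r^{\kappa+1/2})$ in the $C^0$ norm. The latter is also $O(r^\kappa)$ in every $C^m$ norm along the plaque. The result follows from \eqref{interpolation} with $m=2j$. \end{proof}

\subsection{Polynomial behaviour along the leaves}

\begin{prop} \label{polynomial} There is an integer $\ell\ge1$ such that, in every box,
$$\nabla^{\ell+2}S_\psi=O(r^{\kappa+1/4}).$$ \end{prop}

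\begin{proof} Let $\Lambda>1$ be a bound for the norms of $Df$ and $Df^{-1}$ on $\nu$. Choose $\ell$ such that $\Lambda^{\kappa+5/4}\,2^{-\ell-2}\le\frac12$. Cover $M$ with finitely many compact sets $K_i$, each contained in a box. For small $r$, let $\Phi(r)$ be the supremum of the Riemannian norm of $\nabla^{\ell+2}S^i_\psi(z)$, over all $i$, all $z\in K_i$ and all $\psi\in\cM_r$ on the Euclidean space $\nu_z$. It is finite.

Let $z\in K_i$, and choose $i'$ such that $f^{-1}(z)\in K_{i'}$. The map $f$ preserves $\nabla$, and it multiplies the norm of a tensor in $(E^{u*})^{\otimes(\ell+2)}\otimes\nu$ by at most $2^{-\ell-2}\Lambda$. Since $f^{-1}_*\psi\in\cM_{\Lambda r}$, Lemma \ref{natural} gives constants $C$ and $r_0$ such that
$$\Phi(r)\le 2^{-\ell-2}\Lambda\,\Phi(\Lambda r)+Cr^{\kappa+1/4}\quad\text{for } r\le r_0.$$
The function $\Psi(r)=r^{-\kappa-1/4}\Phi(r)$ thus satisfies $\Psi(r)\le\frac12\Psi(\Lambda r)+C$. It is bounded on $[r_0,\Lambda r_0]$, hence on $(0,r_0]$ by iteration. This proves the estimate on the sets $K_i$. Lemma \ref{natural}, applied to the identity, extends it to every box. \end{proof}

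As a first application, the two notions of $C^2$ regularity agree.

\begin{coro} \label{bundles} The bundles $E^u$ and $E^s$ are $C^2$. \end{coro}

\begin{proof} The number $\kappa=15/8$ is admissible, with $k=1$. In a box, fix a unit vector $v\in\R^d$ and set
$$\delta_t(y,x)=t^{-2}\,\partial_yH(y,x)^{-1}\big(H(y+tv,x)-2H(y,x)+H(y-tv,x)\big).$$
As $t\to0$, this converges locally uniformly to $(\partial_yH)^{-1}\partial_v^2H$. We have $\delta_t-\delta_{t/2}=20\,t^{-2}S_\psi$ for some $\psi\in\cM_t$, so $\nabla^{\ell+2}(\delta_t-\delta_{t/2})=O(t^{1/8})$ by Proposition \ref{polynomial}. It follows that $\nabla^{\ell+2}\delta_t$ stays bounded along the sequence $t=2^{-i}$. By \eqref{interpolation}, the continuous functions $\partial_x\delta_t$ converge locally uniformly along this sequence, so $\partial_x\partial_v^2H$ is continuous. The other second derivatives of $\partial_xH$ are continuous by polarisation and Lemma \ref{mixed}. Hence $\partial_xH$ is $C^2$, and so is $E^u$. Reversing time gives the result for $E^s$. \end{proof}

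\section{Directions of smoothness} \label{sec:directions}

\subsection{A cohomological equation} If $V$ is a complement of $E^s$ in $\ker\alpha$, we denote by $\sigma_V:E^{s*}\to V$ the inverse of $v\mapsto\omega(v,\cdot)_{\vert E^s}$. Since $E^s$ is Lagrangian, the difference of two such maps is a section of $\Hom(E^{s*},E^s)$, i.e. a tensor field on the stable leaves.

Fix a smooth complement $V$, obtained by approximating $E^u$, and set
$$Q=\sigma_{E^u}-\sigma_V,\qquad B=\sigma_{f^*V}-\sigma_V.$$
In this subsection and the next, $\nabla$ is the connection of the stable leaves. The tensor $B$ is smooth along stable leaves, and all the $\nabla^mB$ are bounded on $M$. By Corollary \ref{bundles}, $\nabla^2Q$ is continuous on $M$. The invariance of $E^u$ and of $\omega$ gives $Q=B+f^*Q$, hence
\begin{equation} \label{cohomological} Q=\sum_{j=0}^{t-1}f^{j*}B+f^{t*}Q\quad\text{for all integers } t\ge1. \end{equation}

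For $z\in M$, let $A_j=A_j(z)$ be the restriction of $Df^j$ to $E^s_z$. We trivialise $E^s$ along each stable leaf by parallel transport. In particular, a vector $a\in E^s_z$ is also a parallel vector field on $W^s(z)$. In these trivialisations the derivative of $f^j$ on $W^s(z)$ is the constant $A_j$, and
\begin{equation} \label{pull_back} f^{j*}B(w)=A_j^{-1}\,B(f^j(w))\,{}^t\!A_j^{-1}. \end{equation}
The same formula holds for $Q$.

\subsection{The most contracted direction}

\begin{defi} A non zero vector $a\in E^s_z$ is good if:
\begin{enumerate}
\item the sequence $e^{-\e j}\Vert A_j^{-1}\Vert\,\vert A_ja\vert$, $j\geq 0$, is bounded for every $\e>0$;
\item the tensor field $\nabla_a\nabla_aQ$ is smooth on $W^s(z)$.
\end{enumerate} \end{defi}

The set of good vectors is invariant under parallel transport along stable leaves, since the images under $f^j$ of a stable path have lengths tending to $0$. It is invariant under the flow, since $\p^{t*}Q-Q$ is smooth along stable leaves.

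\begin{prop} \label{good_exist} For almost every $z\in M$, the space $E^s_z$ contains a good vector. \end{prop}

\begin{proof} By Oseledets' Theorem, for almost every $z$ we have an invariant splitting $E^s_z=E'_z\oplus E''_z$, where $E'_z$ is associated to the lowest Lyapunov exponent and $E''_z$, possibly trivial, to the other ones. The product $\Vert A_j^{-1}\Vert\,\Vert A_{j\vert E'_z}\Vert$ grows subexponentially, so every vector of $E'_z$ satisfies the first condition.

Let $a_t$ be a unit vector of $E'_z$ that minimises $\vert A_ta_t\vert$. For large $t$, we also have $\vert A_tv\vert\ge\vert A_ta_t\vert$ for all unit vectors $v\in E''_z$. By Poincar\'e recurrence, for almost every $z$ there is an infinite set $\mathcal T$ of positive integers $t$ for which the angle between $E'$ and $E''$ at $f^t(z)$ is bounded below. It follows that
\begin{equation} \label{bounded} \sup_{t\in\mathcal T}\ \Vert A_t^{-1}\Vert\,\vert A_ta_t\vert<\infty. \end{equation}
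After shrinking $\mathcal T$, the vectors $a_t$ converge along $\mathcal T$ to a unit vector $a\in E'_z$. We are going to show that $a$ is good.

Let $\Omega\subset W^s(z)$ be a compact disc containing $z$. The diameter of $f^j(\Omega)$ tends to $0$, so the norms given by our trivialisations on these sets are uniformly comparable to the Riemannian ones. If $b\in E'_z$ is a unit vector and $m\ge1$, then \eqref{pull_back} shows that on $\Omega$ we have
\begin{equation} \label{summable} \big\vert\nabla^m\nabla_b\nabla_b\,f^{j*}B\big\vert\le C_m\Vert A_j^{-1}\Vert^2\,\vert A_jb\vert^2\,\Vert A_j\Vert^m\le C'_m(2/3)^j. \end{equation}
For a tensor field $u$, write $[u](w)=u(w)-u(z)$. By \eqref{bounded} and the uniform continuity of $\nabla^2Q$, we have
$$\big\vert[\nabla_{a_t}\nabla_{a_t}f^{t*}Q](w)\big\vert\le C\,\big\vert\nabla^2Q(f^t(w))-\nabla^2Q(f^t(z))\big\vert\longrightarrow0$$
along $\mathcal T$, for all $w\in\Omega$. We now apply $[\nabla_{a_t}\nabla_{a_t}\,\cdot\,]$ to \eqref{cohomological} and let $t\to\infty$ in $\mathcal T$. Dominated convergence applies by \eqref{summable} with $m=1$, and gives
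$$[\nabla_a\nabla_aQ]=\sum_{j\ge0}[\nabla_a\nabla_af^{j*}B]\quad\text{on }\Omega.$$
By \eqref{summable}, this series converges in every $C^m$ norm.
\end{proof}

We will use good vectors through the following property.

\begin{defi} A vector $a\in\nu_z$ is regular if there is a box in which $z$ lies on the transversal $\{x=0\}$ and $y\mapsto\partial_a^2\partial_xH(y,0)$ is smooth. Here $a$ is seen as a constant vector of $\R^d$, and $\partial_a$ acts on the variable $y$. \end{defi}

\begin{lemma} \label{good_regular} The class of $X$ is regular at every point, and the class of every good vector is regular. \end{lemma}

\begin{proof} Let $w\mapsto\iota(w)$ be an affine parametrisation of $W^s(z)$ near $z$. Define smooth coordinates around $z$, with $p=(w,t)$, by
$$(x,w,t)\mapsto\p^t\Big(\exp_{\iota(w)}\sum_ix_i\,\sigma_V(dw_i)\Big).$$
In these coordinates we have $X=\partial_t$, and good vectors at $z$ extend to constant vectors in the variable $w$. The definition of $Q$ and the invariance of $E^u$ give $\partial_xH((w,t),0)=(Q(w),0)$, where $Q(w)$ is the matrix of $Q$ in the affine coordinates. \end{proof}

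\subsection{Moving along unstable leaves}

\begin{prop} \label{spanning} Assume that there is no intermediate foliation. Let $W$ be an unstable leaf and let $\zeta:\nu_W\to\C$ be a non zero $\R$-linear map. Then the set of points of $W$ at which there is a regular vector $a$ with $\zeta(a)\ne0$ is not negligible in $W$. \end{prop}

\begin{proof} Let us say that a good vector is \emph{essential} if, for each of its neighbourhoods $O$ in the total space of $E^s$, the base points of the good vectors in $O$ form a non negligible subset of $M$. Essential vectors exist. Otherwise the good vectors could be covered by countably many open sets violating this condition, which would contradict Proposition \ref{good_exist}.

Essential vectors are preserved by the flow. They are also preserved by parallel transport along stable leaves. Indeed, the flow of a $C^2$ vector field tangent to $E^s$ preserves negligible sets, and it lifts by parallel transport to a continuous flow on $E^s$ that preserves good vectors.

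For an unstable leaf $W$, let $F_W\subset\nu_W$ be spanned by $X$ and by the essential vectors based at points of $W$. For $z\in W$, let $F_z\subset T_zM$ be the preimage of $F_W$. This field of subspaces contains $E^{cu}$. The derivative of a holonomy map of $W^{cu}$ is, modulo $X$, a composition of some $D\p^t$ with parallel transport in $\nu$. Hence $F/E^{cu}$ is invariant under the holonomy of $W^{cu}$. We are going to show that $F=TM$.

\medskip
\noindent\textbf{Regularity of $F$:} Let $z\in W$, and let $\Sigma$ be a small disc around $z$ in $W^s(z)$. An essential vector based at $z'\in W$ extends to a smooth field of essential vectors on $W^s(z')$. The holonomy of $W^{cu}$ along a path from $z'$ to $z$ in $W$ is $C^2$, so it sends this field to a $C^1$ vector field near $z$ on $\Sigma$, which is tangent to $F$. The values at $z$ of these vector fields span $F_z\cap E^s_z$.

The dimension of $F_z$ is therefore lower semi continuous. The set where it is minimal is closed, and it is a union of weak unstable leaves. These leaves are dense, so the dimension is constant. Consequently $F\cap T\Sigma$ is spanned near $z$ by finitely many $C^1$ vector fields. Locally, $F$ is the pull back of $F\cap T\Sigma$ by the $C^2$ projection along $W^{cu}$, so it is a $C^1$ bundle. It is different from $E^{cu}$, because essential vectors exist.

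\medskip
\noindent\textbf{Integrability of $F$:} The Lie bracket defines a continuous flow invariant tensor $\cL:\Lambda^2F\to TM/F$. Since $F$ is locally a pull back from $\Sigma$, this tensor factors through $\Lambda^2(F/E^{cu})$ and is invariant under the holonomy of $W^{cu}$.

Let $a\in E^s_z$ be essential and let $v\in F_z\cap E^s_z$. The bundle $TM/F$ is a quotient of $E^s$, so the invariance of $\cL$ under $f^j$ gives
$$\vert\cL(a,v)\vert\le C\,\Vert A_j^{-1}\Vert\,\vert A_ja\vert\,\vert A_jv\vert.$$
The right hand side tends to $0$, because $a$ is good and $\vert A_jv\vert\le2^{-j}\vert v\vert$. Essential vectors thus lie in the kernel of $\cL$. So do their images under holonomy, which span $F/E^{cu}$. Hence $\cL=0$, and $F$ is integrable by Frobenius' Theorem. Since there is no intermediate foliation, we get $F=TM$.

\medskip
\noindent\textbf{Conclusion:} If $\zeta(X)\ne0$, the result follows from Lemma \ref{good_regular}. Otherwise, as $F_W=\nu_W$, there is an essential vector $a$, based at some $z\in W$, such that $\zeta(a)\ne0$. Let $\pi$ be the projection of a small neighbourhood of $z$ onto the unstable plaque of $z$, along weak stable plaques. It is a $C^2$ submersion, so preimages of negligible sets are negligible. Using the flow and parallel transport along stable leaves, we lift $\pi$ to a continuous map on $E^s$ that fixes $a$ and preserves good vectors. It sends every good vector close to $a$ to a good vector $a'$, based on $W$, with $\zeta(a')\ne0$. Since $a$ is essential, the base points of these vectors $a'$ form a non negligible subset of $W$. They are regular by Lemma \ref{good_regular}.
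\end{proof}

\section{Smoothness of the foliations} \label{sec:smoothness}

\subsection{An elliptic system} We identify $\Sym^m\R^d$ both with the homogeneous polynomials of degree $m$ on the dual of $\R^d$, and with the homogeneous differential operators $q(\partial)$ of order $m$ with constant coefficients.

\begin{lemma} \label{algebra} Let $\cP$ be a finite dimensional real vector space. Consider vectors $a_1,\dots,a_I\in\R^d$ and linear forms $e_1,\dots,e_I\in\cP^*$. Assume that for every non zero $\zeta\in\Hom(\R^d,\C)$ and every non zero $P\in\cP\otimes\C$, there is an index $i$ such that $\zeta(a_i)\,e_i(P)\ne0$. Then for all large $m$, the linear map
$$(\Sym^{m-2}\R^d)^I\to\Sym^m\R^d\otimes\cP^*,\qquad(b_i)\mapsto\sum_ia_i^2b_i\otimes e_i$$
is surjective. \end{lemma}

\begin{proof} The matrix whose rows are the forms $\zeta(a_i)^2e_i$ is injective for every complex $\zeta\ne0$. Its maximal minors are homogeneous polynomials in $\zeta$ with no common zero except $0$. By the Nullstellensatz, the ideal that they generate contains all homogeneous polynomials of large degree. By Cramer's rule, the product of a maximal minor with any element of $\cP^*$ is a combination of the rows with polynomial coefficients. We conclude by taking homogeneous components and real parts. \end{proof}

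\begin{prop} \label{gain} Assume that there is no intermediate foliation. If $\kappa$ is admissible, then $W^u$ is of class $C^{\kappa'}$ for every $\kappa'<\kappa+1/4$. \end{prop}

\begin{proof} We keep the notations of section \ref{sec:singularities}, and set $\tau=\kappa+1/4$. Fix $z\in M$ and let $W=W^u(z)$. Let $\ell$ be given by Proposition \ref{polynomial}, and let $\cP$ be the space of homogeneous polynomials of degree $\ell$ on $\nu_W^*$.

\medskip
\noindent\textbf{Choice of the transversals:} Let $\zeta\in\Hom(\nu_W,\C)$ and $P\in\cP\otimes\C$ be non zero. The zero set of $P\circ\dev$ is negligible, so Proposition \ref{spanning} gives a regular vector $a$, based at some $z'\in W$, such that $\zeta(a)\,P(\dev(z'))\ne0$. This is an open condition on $(\zeta,P)$. By compactness of the product of the two projective spaces, finitely many regular vectors $a_1,\dots,a_I$, based at points $z_1,\dots,z_I\in W$, are enough for all pairs $(\zeta,P)$.

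Choose a box in which the plaque of some $y_0$ contains $z$ and all the $z_i$. From now on $x$ ranges over a closed ball in $U$, centred at $0$, whose interior contains the $x$ coordinates of these points, and $y$ is close to $y_0$. The box identifies the parallel sections along each plaque with $\R^d$, so the polynomials of degree at most $\ell$ on each plaque are identified with $\cP$.

For each $i$, consider an auxiliary box $H_i$ given by the regularity of $a_i$. The plaque of $y$ meets the transversal $\{x=0\}$ of this box at a point $z_i(y)$ close to $z_i$. The constant vector $a_i$ of the auxiliary box defines a vector of $\nu_{z_i(y)}$, hence a vector $a_i(y)\in\R^d$. Let $e_i(y)\in\cP^*$ be the evaluation at $z_i(y)$. Both $a_i(y)$ and $e_i(y)$ depend continuously on $y$.

Lemma \ref{algebra} applies at $y_0$, and we fix $m\ge k+4$ for which the map is surjective. It remains surjective for $y$ close to $y_0$, with a uniformly bounded right inverse. Given $q\in\Sym^m\R^d$ and $e\in\cP^*$, we can therefore write
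\begin{equation} \label{bezout} q\otimes e=\sum_ia_i(y)^2b_i(y)\otimes e_i(y), \end{equation}
where the $b_i(y)\in\Sym^{m-2}\R^d$ are bounded.

\medskip
\noindent\textbf{Estimate on the transversals:} Fix $\eta\in C^\infty_c(\R^d)$. For $q\in\Sym^m\R^d$, let $\psi_r(q)$ be the measure $r^{-d}(q(\partial)\eta)(h/r)\,dh$. If $q$ is bounded, then this is a bounded multiple of an element of $\cM_{Cr}$. We claim that for bounded $b\in\Sym^{m-2}\R^d$, we have
\begin{equation} \label{at_points} \nabla S_{\psi_r(a_i(y)^2b)}(z_i(y))=O(r^\tau). \end{equation}
By Lemma \ref{natural}, we can compute in the auxiliary box, where $z_i(y)=(0,y')$. The measure becomes $r^{-d}(\partial_{a_i}^2\eta')(h/r)\,dh$, where $\eta'\,dh$ is a linear image of $b(\partial)\eta\,dh$. The function $\eta'$ is bounded with bounded support, and its moments of order at most $k+1$ vanish because $m-2\ge k+2$. Since $H_i(\cdot,0)$ is the identity and the singular part vanishes at $x=0$, its covariant derivative at this point is
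\begin{align*} \int\partial_xH_i(y'+rh,0)\,\partial_{a_i}^2\eta'(h)\,dh&=r^2\int(\partial_{a_i}^2\partial_xH_i)(y'+rh,0)\,\eta'(h)\,dh. \end{align*}
The function $\partial_{a_i}^2\partial_xH_i(\cdot,0)$ is smooth, so this is $O(r^{k+4})$. This proves \eqref{at_points}.

\medskip
\noindent\textbf{Estimate on the plaques:} Consider a scalar component of $\nabla S_{\psi_r(q)}$, in parallel frames that depend continuously on $y$. Let $P(q)\in\cP$ be its Taylor polynomial of degree $\ell$ at $x=0$ for the affine structure. It depends on $y$ and $r$, and it is linear in $q$. Integrating the estimate of Proposition \ref{polynomial} along the plaque, we see that our component differs from $P(q)$ by $O(r^\tau)$. Hence \eqref{at_points} gives $e_i(y)\big(P(a_i(y)^2b)\big)=O(r^\tau)$.

The expression $e(P(q))$ is bilinear in $(q,e)$, so \eqref{bezout} yields
$$e(P(q))=\sum_ie_i(y)\big(P(a_i(y)^2b_i(y))\big)=O(r^\tau).$$
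This holds for every $e\in\cP^*$, so $P(q)=O(r^\tau)$. Therefore $\nabla S_{\psi_r(q)}=O(r^\tau)$ along the plaque. The same is true of $S_{\psi_r(q)}$, which vanishes at $x=0$. We have shown that for every $\eta\in C_c^\infty(\R^d)$ and every multi-index $\beta$ of length $m$,
\begin{equation} \label{local_means} \int H(y+rh,x)\,\partial^\beta\eta(h)\,dh=O(r^\tau), \end{equation}
uniformly in $x$, and in $y$ near $y_0$.

\medskip
\noindent\textbf{Going back to the foliation:} Choose $\eta$ with integral $1$, and set $u(y,r)=\int H(y+rh,x)\eta(h)\,dh$. Integration by parts shows that each derivative of order $m$ of $u$ in $(y,r)$ is $r^{-m}$ times a linear combination of integrals as in \eqref{local_means}, with $\eta$ replaced by functions $h^\gamma\eta(h)$. These derivatives are thus $O(r^{\tau-m})$.

Let $\tau'\in(\kappa,\tau)$ be a non integer, with integer part $j$. By integrating repeatedly in $r$, we find that the derivatives of order $j+1$ of $u$ are $O(r^{\tau'-j-1})$. This bound is integrable at $0$, so $u(\cdot,r)$ converges to $H(\cdot,x)$ in the $C^j$ norm. If $\vert y_1-y_2\vert=\delta$, then integration along the broken line through $(y_1,0)$, $(y_1,\delta)$, $(y_2,\delta)$ and $(y_2,0)$ shows that the derivatives of order $j$ of $H(\cdot,x)$ at $y_1$ and $y_2$ differ by $O(\delta^{\tau'-j})$. Hence $H(\cdot,x)$ is $C^{\tau'}$ near $y_0$, uniformly in $x$. Since $\tau'$ can be taken arbitrarily close to $\tau$, Lemma \ref{mixed} shows that $W^u$ is of class $C^{\kappa'}$ near $z$ for every $\kappa'<\tau$.
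\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{main_alternative}] Let $\kappa^*\ge2$ be the supremum of the numbers $\kappa$ such that $W^u$ is of class $C^\kappa$. If it is finite, then any non integer $\kappa\in(\kappa^*-1/8,\kappa^*)$ is admissible, and Proposition \ref{gain} gives $\kappa^*\ge\kappa+1/4>\kappa^*$. This contradiction shows that $\kappa^*=\infty$. The map $H$ is then smooth in every box, so $W^u$ and $E^u$ are smooth. \end{proof}

\begin{proof}[Proof of Theorem \ref{main_contact}] By Corollary \ref{no_intermediate} and Theorem \ref{main_alternative}, the foliation $W^u$ is smooth. The flow $\p^{-t}$ is the Reeb flow of $-\alpha$, and it satisfies the same hypotheses because a geodesic flow is conjugate to its inverse. Hence $W^s$ is smooth as well, and $\p^t$ is algebraic by Theorem \ref{smooth_case}. \end{proof}

\begin{proof}[Proof of Theorem \ref{main_riemannian}] The smooth map $v\mapsto-v$ exchanges $W^u$ and $W^s$, so both are of class $C^2$. They are smooth by Theorem \ref{main_contact}, and $N$ is locally symmetric by Theorem \ref{smooth_case}. \end{proof}

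\end{document}
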